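# Graph complexes, diffeomorphisms of even-dimensional discs, and tautological relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W_g=\#^g S^n\times S^n$ with $2n\ge 6$. We determine the real homotopy type of the classifying space of the Torelli group of $W_g$ relative to a disc, for every genus and in all degrees. For $g=0$ this computes all rational homotopy groups of $B\mathrm{Diff}_\partial(D^{2n})$ and $B\mathrm{Top}(2n)$ in terms of graph cohomology. For every $g$ it gives all relations among tautological classes on the Torelli space, and determines the tautological ring $R^*(W_g,D^{2n})$ modulo nilpotents.

## 1. Introduction

Throughout, $n\ge3$, and $\mathrm{Tor}_g\le \mathrm{Diff}(W_g,D^{2n})$ is the subgroup acting trivially on $H_n(W_g;\mathbb Z)$. Thus $\mathrm{Tor}_0\simeq\mathrm{Diff}_\partial(D^{2n})$. The tautological rings $R^*(W)$ and $R^*(W,D^{2n})$ are the subrings of the rational cohomology of $B\mathrm{Diff}^+(W)$ and $B\mathrm{Diff}(W,D^{2n})$ generated by the classes $\kappa_c=\int_\pi c(T_\pi)$.

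### Previous results

Randal-Williams [RW1] bounds tautological rings from above using trace identities and the signature theorem, and from below using torus actions. This leaves open whether the algebraic relations are the only ones. Torus actions cannot decide this in general: for instance, a nontrivial action never fixes a disc. The underlying problem is to describe the cohomology of diffeomorphism groups outside the stable range. The best results I know of are the following.

* **Large genus.** Kupers and Randal-Williams [KRW1, KRW2] presented a ring $\mathcal A_g$ of twisted tautological classes. They proved that it equals $H^*(B\mathrm{Tor}_g;\mathbb Q)$ in a range of degrees tending to infinity with $g$.
* **Tautological rings.** For $n$ odd, $R^*(W_g)$ and $R^*(W_g,D^{2n})$ are known modulo nilpotents [GGRW]. For $n$ even, $R^*(W_g)$ is finitely generated, of Krull dimension at least $n$ [RW1, RW2].
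* **Discs.** The rational homotopy groups of $B\mathrm{Diff}_\partial(D^{2n})$ are known up to degree roughly $4n$, and beyond that outside certain bands which eventually overlap [KRW3]; see also [KrRW]. Nonzero classes come from topological Pontryagin classes (Weiss [We], Krannich–Kupers [KK]) and from trivalent graphs (Watanabe [Wa]; see [BW] for further constructions from graphs). Randal-Williams' ICM address [RW3] proposes that Pontryagin–Weiss classes and graph homology account for everything in even dimensions.

### New results

In §2 we define an explicit differential graded algebra $\mathcal M_g$ of decorated graphs.

**Theorem A.** *For all $n\ge3$ and $g\ge0$ there is a quasi-isomorphism of commutative differential graded algebras*
$$\mathcal M_g\otimes\mathbb R\longrightarrow\Omega^*(B\mathrm{Tor}_g).$$

Let $GC_{2n}$ be Kontsevich's graph complex over $\mathbb Q$. It is spanned by connected graphs without loops or multiple edges, with all valences at least 3, and with the edges ordered up to sign. The degree is $(2n-1)\#\text{edges}-2n\,\#\text{vertices}$. The differential is the signed sum of edge contractions.

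**Theorem B.** *For all $2n\ge6$ and $j\ge1$,*
$$\dim\pi_j(B\mathrm{Diff}_\partial(D^{2n}))\otimes\mathbb Q=\dim H^j(GC_{2n})+\begin{cases}1&j=2n-1,\ 2n+3,\ 2n+7,\dots\\0&\text{otherwise.}\end{cases}$$
*In degrees $*\ge2$, writing $\mathbb Q[j]$ for a line in degree $j$,*
$$\pi_*(B\mathrm{Top}(2n))\otimes\mathbb Q\cong\mathbb Q[2n]\oplus\bigoplus_{i\ge1}\mathbb Q[4i]\oplus H^{*-2n-1}(GC_{2n})^\vee .$$

By Willwacher's theorem [Wi], the rank of $\pi_{(2n-2)\ell-2n}B\mathrm{Diff}_\partial(D^{2n})$ is therefore at least the dimension of the weight $\ell$ part of the Grothendieck–Teichmüller Lie algebra. By Brown's theorem [Br] this grows exponentially in $\ell$.

For $n$ even, a *Frobenius datum of genus $g$* consists of:

* a commutative $\mathbb C$-algebra $A$ of dimension $2g+2$, with a functional $\int:A\to\mathbb C$ for which the pairing $\int ab$ is nondegenerate;
* elements $p_i\in A$ for $n/4<i<n$;
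* a maximal ideal $\mathfrak m$ containing the $p_i$ and the element $e=\sum b_jb_j^\vee$, where $b_j,b_j^\vee$ are dual bases.

We put $p_n=e^2$ and set all other Pontryagin classes to zero. We require $\int\mathcal L_i(p)=0$ for every Hirzebruch polynomial $\mathcal L_i$, $i\ge0$.

**Theorem C.**

1. *For every $g\ge 0$, the map $\mathcal A_g\to H^*(B\mathrm{Tor}_g;\mathbb Q)$ is injective in all degrees. A polynomial in the $\kappa_c$ is nilpotent in $R^*(W_g,D^{2n})$ if and only if it is nilpotent in $\mathcal A_g$.*
2. *For $n$ even and $g\ge1$, such a polynomial is nilpotent if and only if it vanishes under $\kappa_c\mapsto\int c(p,e)$ for every Frobenius datum of genus $g$.*
3. *For $n$ even, $R^*(W_g,D^{2n})$ and $R^*(W_g)$ have Krull dimension at least $g\lceil 3n/4\rceil$.*

A single torus action on $W_g$, with $n$ even, detects Krull dimension at most $n$. We do not treat odd dimensions or dimension 4, and for the ring $R^*(W_g)$ we obtain only the lower bound.

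### Method

Multiple disjunction [GK] expresses $B\mathrm{Tor}_g$, in any range of degrees, as the homotopy limit of a punctured cube of Torelli spaces of arbitrarily large genus. The cohomology of each of these spaces is known. To compute the limit we need cochain models that are strictly compatible with the maps in the cube. We obtain them from configuration space integrals, using a propagator that vanishes when two points are far apart in a fixed plane.

The integrals go back to Kontsevich [Ko] and Axelrod–Singer [AS]. Graphs decorated by cohomology classes appear in [CW, FNW], and Proposition 2.2 is an argument of the kind used in [FNW, KRW1]. Localising propagators is an idea of Kuperberg–Thurston [KT]. Lemma 4.1 is a strict form of a vanishing theorem of Khoroshkin–Willwacher [KW], and its proof is related to the flat-space calculation of [BG].

## 2. The graph algebra

Let $H=H^n(W_g;\mathbb Q)$, placed in degree $n$. Choose bases with $\int u_j^\#u_l=\delta_{jl}$ and put $\omega=\sum u_j\otimes u_j^\#$. This tensor is graded symmetric, and
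$$\int_{W_g\times W_g}\omega\cdot(v\times w)=\int_{W_g}vw.\tag{1}$$
Let $P=\mathbb Q[p_i: n/4<i<n]$, with $|p_i|=4i$.

For a finite set $A$, consider the free graded-commutative algebra on the following symbols:

* $\eta_{ab}=\eta_{ba}$, of degree $2n-1$, for $a\ne b$ in $A$;
* $p_{i,a}$, of degree $4i$, for $a\in A$ and $n/4<i<n$;
* $v_a$, of degree $n$, for $a\in A$, depending linearly on $v\in H$.

A monomial is a *graph* with vertex set $A$, edges $\eta_{ab}$, legs $v_a$, and a monomial decoration $c_a\in P$ at each vertex. Since $\eta_{ab}^2=0$, there are no multiple edges. The *degree* of the graph is the degree of the monomial minus $2n|A|$.

The valence of a vertex counts both edges and legs. A graph is *admissible* if every vertex has
$$w(a):=|c_a|+n(\mathrm{val}(a)-2)>0 .$$
In particular, undecorated vertices have valence at least 3.

Let $\mathcal G_g$ be the span of admissible graphs modulo relabelling of vertices. Under disjoint union it is the free graded-commutative algebra on connected graphs. Define
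$$d\Gamma=\sum_{\{a,b\}}\left(\frac{\partial\Gamma}{\partial\eta_{ab}}\Big|_{a=b}-\omega_{ab}\,\frac{\partial\Gamma}{\partial\eta_{ab}}\right),\qquad \omega_{ab}=\sum_j (u_j)_a(u_j^\#)_b .$$
The first term contracts an edge, and the second cuts it into two legs. Contraction adds the values of $w$ and cutting preserves them, so both preserve admissibility. Operations on different edges anticommute, so $d^2=0$.

Write $\kappa_c(v_1,\dots,v_r)$ for the one-vertex graph with decoration $c$ and legs $v_1,\dots,v_r$. We allow $c\in P[e]$ by reading $e$ as $\omega_{aa}$. Regard $\mathcal L_i$ as an element of $P[e]$ by setting $p_n=e^2$, and $p_j=0$ for $j\le n/4$ or $j>n$. Put
$$\mathcal M_g=\mathcal G_g\otimes\Lambda(\xi_i:4i>2n),\qquad|\xi_i|=4i-2n-1,\qquad d\xi_i=\kappa_{\mathcal L_i}.$$

Let $s$ be the number of edges plus the number of $\xi$'s. The differential lowers $s$ by one, so $H^*(\mathcal M_g)$ is graded by $s$. Its part with $s=0$ is the ring $\mathcal A_g$ generated by the $\kappa_c(v_1,\dots,v_r)$ of positive degree, multilinear and graded symmetric in the $v$'s, subject to
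$$\sum_j\kappa_c(v_1,\dots,v_l,u_j)\,\kappa_{c'}(u_j^\#,v_{l+1},\dots,v_r)=\kappa_{cc'}(v_1,\dots,v_r),\qquad\kappa_{\mathcal L_i}=0.\tag{2}$$
This is the presentation of [KRW1, Theorem A], with their relation (iv) used to eliminate $e$.

**Lemma 2.1.** *A graph of degree $j$ has at most $2j$ vertices and at most $2j$ legs. A connected graph with $L$ legs has degree at least $(n-1)L-2n+3$.*

*Proof.* Suppose the vertex $a$ has $\epsilon_a$ edges and $l_a$ legs. The degree of the graph is the sum of the numbers
$$\delta_a=w(a)-\tfrac12\epsilon_a=|c_a|+nl_a+(n-\tfrac12)\epsilon_a-2n .$$
Checking valences $0,1,2$ and $\ge3$ gives $\delta_a\ge\frac12\max(1,\mathrm{val}(a))$. This proves the first claim.

Also $|c_a|+\mathrm{val}(a)\ge3$, which rearranges to $\delta_a\ge(n-1)l_a+(n-\frac32)(\epsilon_a-2)$. Sum over $a$, and use $\sum(\epsilon_a-2)\ge-2$ for a connected graph. ∎

Thus $\mathcal G_g$ and $\mathcal M_g$ are of finite type and generated in positive degrees. Ordering the generators by $s$ shows that they are Sullivan algebras.

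**Proposition 2.2.** *Given $N$, for all sufficiently large $g$ we have $H^*(\mathcal M_g)=\mathcal A_g$ in degrees $\le N$.*

*Proof.* The reductive group $\mathbf G=O(H)$ or $Sp(H)$ acts on $\mathcal M_g$. By Lemma 2.1, every irreducible representation occurring in degrees $\le N+1$ lies in some $H^{\otimes t}$ with $t\le2N+2$. So it suffices to show, for these $t$, that the cohomology of $(\mathcal M_g\otimes H^{\otimes t})^{\mathbf G}$ is concentrated in $s=0$ in graph degrees $\le N$.

For large $g$, the fundamental theorems of invariant theory give a basis of the relevant invariant tensors indexed by perfect matchings. In our range, $(\mathcal G_g\otimes H^{\otimes t})^{\mathbf G}$ therefore agrees with the following complex $\mathcal C_t$, which is independent of $g$. Its graphs have solid edges $\eta_{ab}$ and dashed edges $\omega_{ab}$. A dashed edge may be a loop, and may end at one of $t$ external points, each of which is used exactly once. The differential contracts a solid edge or makes it dashed.

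Filter $\mathcal C_t$ by the number of vertices. On a fixed vertex set, the associated graded differential is the Koszul differential $\eta_{ab}\mapsto-\omega_{ab}$ for $a\neq b$. It preserves valences and decorations, so the admissible graphs form a direct summand. Taking coinvariants for relabelling is exact. Hence the cohomology of the associated graded has as a basis the graphs with no edge of either kind between distinct vertices. These have $s=0$, so they also form a basis of $H^*(\mathcal C_t)$.

It follows that $H^*(\mathcal C_t)$ is free over the polynomial ring on the $\kappa_c$, where $c$ runs over the monomials of $P[e]$ of degree $>2n$. Every coefficient of $\mathcal L_i$ is nonzero [BB], and every integer $i>n/2$ is a sum of integers in $(n/4,n]$. So the $\kappa_{\mathcal L_i}$ are nonzero linear forms in these polynomial generators. They have distinct degrees, and hence form a regular sequence. Adjoining the $\xi_i$ therefore leaves the cohomology concentrated in $s=0$. ∎

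## 3. Quoted results

**(Q1)** [KRW1, Theorems A, B; KRW2, Theorem A]. In the universal bundle over $B\mathrm{Tor}_g$, each $v\in H$ extends uniquely to a class $\iota(v)$ vanishing on the section given by the fixed disc. The assignment
$$\kappa_c(v_1,\dots,v_r)\mapsto\int_\pi c(T_\pi)\,\iota(v_1)\cdots\iota(v_r)$$
defines a ring map $\mathcal A_g\to H^*(B\mathrm{Tor}_g;\mathbb Q)$. It is an isomorphism in a range of degrees tending to infinity with $g$.

**(Q2)** [KRW2, Theorem C; Ku]. The space $B\mathrm{Tor}_g$ is nilpotent, with finitely generated homotopy groups. We need this only for large $g$.

**(Q3)** [Kr]. The group $\pi_0\mathrm{Tor}_g$ is a central extension of $\mathrm{Hom}(H_n(W_g;\mathbb Z),S\pi_nSO(n))$ by a finite group, compatibly with stabilisation. The group $S\pi_nSO(n)$ has rank one if $n\equiv3 \pmod 4$, and is finite otherwise.

**(Q4)** [GK, Theorem B]. Let $M$ be a $2n$-manifold and $k\geq 2$. Let $Q_1,\dots,Q_k\subset M$ be disjoint compact submanifolds, with $Q_i$ of handle dimension $\le n$ relative to $Q_i\cap\partial M$. Then the cube $T\mapsto\mathrm{Emb}(\bigcup_{i\in T}Q_i,M)$ of embeddings fixed on $\partial M$ is $\nu(k)$-cartesian, where
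$$\nu(k)=k(n-2)-2n+3 .$$

**(Q5)** We use the following standard facts of Sullivan theory [Su, FHT]. For a simplicial set $B$, write $\Omega^*(B)$ for the algebra of compatible smooth forms on its simplices. Let $\Lambda V$ be a real Sullivan algebra of finite type, generated in positive degrees. Write $H^*(V)$ for the cohomology of the linear part of the differential, and $\langle\Lambda V\rangle=\mathrm{Hom}(\Lambda V,\Omega^*(\Delta^\bullet))$ for the realisation.

(a) Chain maps $V\to\Omega^*(\Delta^\bullet)\wedge dt$ form a simplicial vector space, whose natural map to the loop space of $\langle\Lambda V\rangle$ is a weak equivalence. In particular $\pi_j\langle\Lambda V\rangle=H^j(V)^\vee$ for $j\ge2$. After looping, homotopy limits of realisations are computed from the chain complexes $V^\vee$.

(b) Let $B$ be nilpotent with finitely generated homotopy groups, and with real minimal model $\Lambda V_B$. A map $f:\Lambda V\to\Omega^*(B)$ induces a map $H^*(V)\to V_B$, its *linearisation*. In degrees $\ge2$ this is dual to $\pi_*(B)\otimes\mathbb R\to\pi_*\langle\Lambda V\rangle$. If $f$ is a cohomology isomorphism in degrees $\le N$, the linearisation is an isomorphism in degrees $\le N-2$. If the linearisation is an isomorphism, then $f$ is a quasi-isomorphism.

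## 4. A vanishing lemma

Let $V\to Y$ be an oriented Euclidean vector bundle of even rank, with metric connection $\nabla$ and curvature $R$. Up to normalising constants, which will play no role, its Mathai–Quillen form [MQ] is
$$\tau=\int^\chi\exp\left(-\tfrac12|y|^2+i\langle\nabla y,\chi\rangle+\tfrac12\langle\chi,R\chi\rangle\right).$$
Here $y$ is the fibre coordinate, $\chi$ is a vector of odd variables, and $\int^\chi$ takes the top coefficient in $\chi$. The form $\tau$ is closed, natural, multiplicative under direct sums, and has fibre integral one.

Suppose $V$ has rank $2n$. Integrating $\tau$ along rays gives a $(2n-1)$-form $\psi$ on the sphere bundle, with fibre integral one. Its differential is pulled back from $Y$. It is invariant under the antipodal map, since $-1\in SO(2n)$. For the trivial connection it is the normalised volume form.

Let $FM_A(V)\to Y$ be the bundle of compactified configurations of the set $A$ in the fibres of $V$, modulo translation and positive scaling. Let $\psi_{ab}$ be the pullback of $\psi$ along the direction from $a$ to $b$.

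**Lemma 4.1.** *For every graph with vertex set $A$ and edge set $E$, without loops or multiple edges and with $|A|\ge3$,*
$$\int_{FM_A(V)/Y}\ \prod_{ab\in E}\psi_{ab}=0\quad\text{in }\Omega^*(Y).$$

*Proof.* If the graph is disconnected, the integrand is pulled back from a bundle of smaller fibre dimension, so the integral vanishes. Assume it is connected. Then $|E|\ge2$. After directing the edges, the coboundary $\delta:K=\mathbb R^A/\mathbb R\to\mathbb R^E$ is injective.

Regard $t\in(0,\infty)^E$ as a diagonal matrix. Pull back the Mathai–Quillen form of $V\otimes\mathbb R^E$ along
$$(0,\infty)^E\times\big((V\otimes K)\setminus0\big)\to V\otimes\mathbb R^E,\qquad(t,x)\mapsto y=t\,\delta x .$$
This map factors through the quotient by the scaling $(t,x)\sim(\lambda t,\lambda^{-1}x)$. We integrate over the fibres of that quotient in two ways.

On the slice $|x|=1$, integrating first over $t$ gives $\pm\prod\psi_{ab}$. So we obtain the integral in the statement, up to sign. The convergence is absolute: in the variables $t_e|(\delta x)_e|$, the form extends smoothly to $[0,\infty)^E\times FM_A(V)$ and has Gaussian decay.

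On the slice $\sum t_e=1$, integrate first over $x$. We claim that the result contains no $dt$. Since the simplex $\sum t_e=1$ has positive dimension, the claim proves the lemma.

Let $K_t=t\,\delta K$, let $\Pi$ be the orthogonal projection of $\mathbb R^E$ onto $K_t^\perp$, and put $\theta=\mathrm{diag}(dt_e/t_e)$. Then $\nabla y=t\,\delta\nabla x+\theta y$. Only terms of top degree in $\nabla x$ contribute, and these use all the odd variables belonging to $V\otimes K_t$. Up to a constant, the integral over $x$ is therefore
$$\int^{\chi\in V\otimes K_t^\perp}\int_{V\otimes K_t}\exp\left(-\tfrac12|y|^2+i\langle\theta y,\chi\rangle+\tfrac12\langle\chi,R\chi\rangle\right)dy .$$
Evaluating the Gaussian integral gives a constant multiple of
$$\mathrm{Pf}(R\otimes1\pm1\otimes\Theta),\qquad\Theta=\Pi\theta(1-\Pi)\theta\Pi .$$

Since $\theta$ is a diagonal matrix of 1-forms, $\theta^2=0$. Hence $\Theta=-(\Pi\theta\Pi)^2$. An even power of a matrix of 1-forms has trace zero, so $\mathrm{tr}\,\Theta^j=0$ for all $j\ge1$.

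Because $V$ has even rank, the Pfaffian is an $O(K_t^\perp)$-invariant polynomial in the skew matrix $\Theta$. It is therefore a polynomial in these traces, with coefficients depending on $R$. So it equals its value at $\Theta=0$, which contains no $dt$. ∎

## 5. Configuration space integrals compatible with stabilisation

### 5.1 The Euclidean propagator

Write $x=(x',x'')\in\mathbb R^2\times\mathbb R^{2n-2}$. Choose a smooth function $\rho:\mathbb R\to[0,1]$ equal to 1 on $(-\infty,\frac12]$ and to 0 on $[1,\infty)$. Put
$$\Phi(x,y)=\Big(x'-y',\ \ \rho(|x'-y'|)\big[\rho(|y''|^2-|x''|^2)\,x''-\rho(|x''|^2-|y''|^2)\,y''\big]\Big).$$
Then $\Phi(y,x)=-\Phi(x,y)$, and $\Phi=x-y$ near the diagonal.

The map $\Phi$ vanishes only on the diagonal. Indeed, if $x'=y'$ and $|x''|\ge|y''|$, the second entry is $x''-\lambda y''$ with $\lambda\in[0,1]$. If this is zero then $|x''|=|y''|$, so $\lambda=1$ and $x=y$.

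Let $\eta_{\mathbb R}$ be the pullback of the normalised volume form of $S^{2n-1}$ along $\Phi/|\Phi|$. It is closed and symmetric, and has two further properties.

* **(E1)** It vanishes where $|x'-y'|>1$, because there $\Phi/|\Phi|$ takes values in a circle.
* **(E2)** Where $|x''|^2>|y''|^2+1$, it depends on $y$ only through $y'$. So there each of its terms has degree at least $2n-3$ in $dx$.

### 5.2 A cube of Torelli spaces

Fix integers $k\ge0$, $m\ge1$ and $h\ge0$, and write $[k]=\{1,\dots,k\}$. Choose points $z_0=0,z_1,\dots,z_k$ in $\mathbb R^2\times0$, each at distance more than $m+10$ from the convex hull of the others.

Form $X$ from $\mathbb R^{2n}$ by connected sum with $W_g$ near $z_0$ and with $W_h$ near each other $z_i$, inside balls of radius $\frac12$. Fix a smooth map $q_0:X\to\mathbb R^{2n}$ which is the identity outside these balls and sends each modified ball into the original one. We have an orthogonal decomposition $H^n_c(X;\mathbb Q)=H_0\oplus\dots\oplus H_k$.

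Let $D_i$ be the open unit ball about $z_i$. For $S\subset[k]$, let $C_S$ be the convex hull of the $D_i$ with $i\in S\cup\{0\}$. Put
$$U_i=q_0^{-1}D_i,\qquad K_S=q_0^{-1}C_S,\qquad H_S=H_0\oplus\bigoplus_{i\in S}H_i .$$
Define $C_S^+$, $U_i^+$ and $K_S^+$ in the same way, using balls of radius 2. Below, "$i\notin S$" means $i\in[k]\setminus S$.

Let $G_S$ be the simplicial group of smooth families of diffeomorphisms of $X$ which are compactly supported in $K_S$ and act trivially on homology. Put
$$B_S=\operatorname*{hocolim}_{T\subset S}BG_T\simeq B\mathrm{Tor}_{g+h|S|}.$$
These are simplicial subsets of $B=B_{[k]}$, and $B_S\cap B_T=B_{S\cap T}$.

The universal $X$-bundle over $B$ is $\Delta^p\times X$ over each $p$-simplex. Over $B_S$ its gluing maps lie in $G_S$, so it is canonically trivial outside $K_S$. Forms on this bundle, or on associated bundles, mean compatible families of smooth forms over the simplices.

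Let $X[A]$ be the Axelrod–Singer compactification along the diagonals of the space of configurations of $A$ in $X$. It is a manifold with corners, proper over $X^A$ and natural under diffeomorphisms. Its codimension-one faces correspond to collisions of subsets with at least two elements [AS]. The boundary of $X[2]$ is the tangent sphere bundle.

### 5.3 Integration data

*Data* on a family of copies of $X$ consist of:

* a metric and a metric connection on the vertical tangent bundle, which determine Pontryagin forms and the form $\psi$ of §4;
* a smooth map $q$ from the total space to $\mathbb R^{2n}$;
* closed $n$-forms $\alpha(v)$, linear in $v\in H^n_c(X)$, with fibrewise compact support and representing $v$ on each fibre;
* a $(2n-1)$-form $\eta$ on the associated $X[2]$-bundle, invariant under exchanging the two points, such that
$$d\eta=-\sum_j\alpha(u_j)\times\alpha(u_j^\#),\qquad\eta|_{\partial X[2]}=\psi+\lambda,\tag{3}$$
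where $\lambda$ is pulled back from the total space of the $X$-bundle.

We will fix *standard data* on the single manifold $X$ with the following properties. The metric and connection are Euclidean outside a compact subset of $\bigcup U_i$, and $q=q_0$. For $v\in H_i$, the form $\alpha(v)$ is compactly supported in $U_i$. Finally, $\eta=(q\times q)^*\eta_{\mathbb R}$ outside a compact subset of $\bigcup(U_i^+)^2$.

Data over a simplex of $B_S$ have *type $S$* if the following hold.

**(T1)** The metric, the connection, $q$ and all $\alpha(v)$ are standard outside a compact subset of $K_S$, and $q(K_S)\subset C_S$. For $v\in H_i$ with $i\notin S$, the form $\alpha(v)$ is standard everywhere.

**(T2)** The form $\eta$ is standard on $(U_i^+)^2$ for $i\notin S$. It equals $(q\times q)^*\eta_{\mathbb R}$ outside a compact subset of $(K_S^+)^2\cup\bigcup_{i\notin S}(U_i^+)^2$.

By (T1), the form $(q\times q)^*\eta_{\mathbb R}$ is defined, and satisfies (3), away from the closure of $K_S^2\cup\bigcup_{i\notin S}U_i^2$. Standard data have every type. For $T\subset S$, data of type $T$ have type $S$.

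**Lemma 5.1.** *Standard data exist, and can be chosen independently on each $U_i^+$. There are data over $B$ which are standard over vertices and have type $S$ over $B_S$ for every $S$. Any such data given over $B_\emptyset$ can be extended to $B$.*

*Proof.* Let $K$ be one of $K_S$, $K_S^+$ or $U_i^+$. Then $H_c^*(K)$ vanishes below degree $n$, so $H_c^*(K^2)$ vanishes below degree $2n$.

Consider the complex of compactly supported forms on $K[2]$ whose restriction to the boundary is pulled back from $K$. It computes $H_c^*(K^2)$. Indeed, both it and $\Omega_c^*(K^2)$ surject onto $\Omega^*_c(K)$, with kernels computing the compactly supported cohomology of the complement of the diagonal. The same holds after taking the product with $(\Delta^p,\partial\Delta^p)$.

*Standard data.* Choose everything except $\eta$. By a partition of unity, choose $\eta'$ satisfying all the requirements except the differential equation in (3). The error
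$$\beta=d\eta'+\sum\alpha(u_j)\times\alpha(u_j^\#)$$
is a cocycle in the complex above for each $U_i^+$. Its class lies in $H_c^{2n}((U_i^+)^2)=H_i\otimes H_i\otimes\mathbb R$. By Stokes' theorem and (1), its pairing with $\alpha(v)\times\alpha(w)$ is $-\int vw+\int vw=0$. So $\beta$ is exact. Subtract a primitive from $\eta'$, and symmetrise.

*Extension.* We use induction over the nondegenerate simplices of dimension $p\ge1$. Let $S$ be minimal such that the simplex lies in $B_S$. The data on its boundary have type $S$.

The metric, the connection and $q$ extend by convexity.

For $v\in H_S$, the obstruction to extending $\alpha(v)$ as a closed form compactly supported in $K_S$ lies in $H_c^{n+1-p}(K_S)$. This group is zero for $p\ge2$. For $p=1$ the obstruction is the difference of the classes at the two ends, which vanishes because $G_S$ acts trivially on homology.

Finally, extend $\lambda$, and then extend $\eta$ to a form $\eta'$ satisfying (T2) and the boundary condition in (3). The error $\beta$ is compactly supported over $(K_S^+)^2$ and vanishes over $\partial\Delta^p$. Its class lies in $H_c^{2n-p}((K_S^+)^2)=0$. Correct and symmetrise as before. ∎

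### 5.4 The integrals

Let $\Gamma$ be a graph with vertex set $A$. Substitute $\eta$, the Pontryagin forms and the forms $\alpha(v)$ for its symbols. This gives a form $\varphi_\Gamma$ on the $X[A]$-bundle.

**Lemma 5.2.** *If $\Gamma$ is admissible, then $\varphi_\Gamma$ has compact support over each simplex.*

*Proof.* We may assume that $\Gamma$ is connected. Choose $r$ so that $C^+_{[k]}$ lies in the ball of radius $r$. For a configuration $(x_a)$ put $y_a=q(x_a)$. If $|y_a|>r$, then every edge at $a$ carries the form $\eta_{\mathbb R}(y_a,y_b)$.

Suppose there is a nonempty subset $A'\subset A$ such that, for all $a\in A'$ and $b\notin A'$,
$$|y_a|>r\qquad\text{and}\qquad|y_a''|^2>|y_b''|^2+1 .$$
We claim that $\varphi_\Gamma$ vanishes near this configuration. If a vertex of $A'$ has a leg or a nontrivial decoration, the corresponding factor is zero. Otherwise each vertex of $A'$ has at least three edges. An edge within $A'$ has degree $2n-1$ in the $dy_a$ with $a\in A'$. By (E2), an edge leaving $A'$ has degree at least $2n-3\ge n-\frac12$ in them. The total is at least $3(n-\frac12)|A'|>2n|A'|$, which proves the claim.

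If some $|y_a''|^2>r^2+2|A|$, then such an $A'$ exists by the pigeonhole principle. Suppose instead that some $|y_a'|>r+|A|$. If all $|y_b'|>r$, take $A'=A$. If not, connectedness and (E1) give an edge whose form vanishes. So the support is bounded, and hence compact. ∎

Define $I(\Gamma)=\int_{X[A]}\varphi_\Gamma\in\Omega^*(B)$.

**Proposition 5.3.** *The map $I:\mathcal G_{g+hk}\to\Omega^*(B)$ is a map of differential graded algebras. It sends one-vertex graphs to representatives of the classes in (Q1).*

*Proof.* Multiplicativity is Fubini's theorem. To compute $dI(\Gamma)$ we apply Stokes' theorem, as Lemma 5.2 allows. By (3), the term $d\varphi_\Gamma$ gives the cutting terms of $d\Gamma$.

On the face where $A'\subset A$ collides, the edges within $A'$ restrict to $\psi_{ab}+\lambda$. All other factors are pulled back from the collapsed configuration. If $|A'|\ge3$, expand the product; every term integrates to zero by Lemma 4.1. If $A'=\{a,b\}$, the integral over the sphere is one when $ab$ is an edge, and zero otherwise. This gives the contraction terms. The signs agree with §2 because $X$ has even dimension and, as a current, $d\eta$ is the diagonal minus $\omega$.

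The fibrewise one-point compactification is the universal bundle, with its fixed disc at infinity. The form $\alpha(v)$ vanishes near infinity, so it represents $\iota(v)$. The Euclidean framing extends stably over infinity, so our Pontryagin forms represent the vertical Pontryagin classes. This proves the last assertion. ∎

**Lemma 5.4 (locality).** *Let $\Gamma$ be connected and admissible, with at most $m$ vertices, and let $i\notin S$. Over $B_S$, the form $\varphi_\Gamma$ vanishes at every configuration meeting $U_i^+$.*

*Proof.* The region $|q(x)'-z_i|<m+4$ is disjoint from $K_S^+$ and from the other $U_j^+$. Suppose $x$ lies in this region and $(x,y)$ lies in the support of $\eta$. By (T2) and (E1), either both points lie in $U_i^+$, or $|q(x)'-q(y)'|\le1$.

Since $\Gamma$ is connected, a configuration in the support of $\varphi_\Gamma$ which meets $U_i^+$ therefore lies entirely in this region. There the bundle is trivial and all the data are standard. So near such a configuration, $\varphi_\Gamma$ is pulled back from the fibre $X[A]$. Its degree exceeds $\dim X[A]$, because $\Gamma$ has positive degree. Hence it is zero. ∎

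Let $\mathcal M_S\subset\mathcal M_{g+h|S|}\otimes\mathbb R$ be generated by the $\xi_i$ and by the connected graphs with at most $m$ vertices and with legs in $H_S$. It is closed under $d$. By Lemma 2.1 it contains everything of degree $\le m/2$. For $T\subset S$, the projection $H_S\to H_T$ preserves $\omega$, so it induces a map $\mathcal M_S\to\mathcal M_T$ of differential graded algebras.

By (Q1), each $I(\kappa_{\mathcal L_i})$ is exact on $B$. Choose a primitive and call it $I(\xi_i)$.

**Corollary 5.5.** *The integrals define a strictly commuting map of cubes $\mathcal M_S\to\Omega^*(B_S)$. We can arrange that, on graphs, the map for $S=\emptyset$ agrees with the map given by any previously chosen data for $k=0$.*

*Proof.* If a graph generator has a leg in $H_i$ with $i\notin S$, then over $B_S$ its integrand is supported on configurations meeting $U_i$. By Lemma 5.4 its integral vanishes on $B_S$. This proves the first statement.

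The space $B_\emptyset$ does not depend on $k$. Given data on it for $k=0$, insert standard data on the $U_i^+$ for $i\ge1$, and extend over $B$ by Lemma 5.1. The old and new integrands over $B_\emptyset$ agree on configurations avoiding these $U_i^+$. On the remaining configurations both vanish by Lemma 5.4, which for the old data we apply with $h=0$. ∎

## 6. Proof of Theorem A

Fix data for $k=0$. This gives a map $I:\mathcal G_g\otimes\mathbb R\to\Omega^*(B_\emptyset)$, where $B_\emptyset\simeq B\mathrm{Tor}_g$.

Fix $N\ge2$. Choose $k\ge2$ with $\nu(k)\ge N+3$. Put $N'=N+k+3$ and $m=2N'+2$. Finally, choose $h$ so large that (Q2) holds, and (Q1) and Proposition 2.2 hold in degrees $\le N'$, for every genus $\ge h$. This order of choices is possible because $\nu(k)$ does not depend on $h$.

Write $\mathcal M_S=\Lambda V_S$ and $Y_S=\langle\mathcal M_S\rangle$. Corollary 5.5 gives a map of cubes $B_S\to Y_S$, and hence a commutative square
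$$\begin{array}{ccc}B_\emptyset&\longrightarrow&\operatorname{holim}_{S\ne\emptyset}B_S\\ \downarrow&&\downarrow\\ Y_\emptyset&\longrightarrow&\operatorname{holim}_{S\ne\emptyset}Y_S .\end{array}$$

**Step 1. The top map is an isomorphism on $\pi_j$ for $2\le j\le N$.**

Join the ball of radius $\frac34$ about $z_0$ to the corresponding balls about the $z_i$, $i\in S$, by thin tubes along line segments. The preimages in $X$ are compact manifolds $M_S\subset K_S$, increasing with $S$. Each is the boundary connected sum of a punctured $W_g$ and $|S|$ punctured copies of $W_h$.

Let $M=M_{[k]}$, and let $Q_i\subset M$ be the union of the $2h$ handles of index $n$ in the $i$th summand. Each handle is a thickening of its cocore, so $Q_i$ has handle dimension $n$ relative to $Q_i\cap\partial M$. The inclusions
$$K_S\supset M_S\subset \overline{M\setminus\textstyle\bigcup_{i\notin S}Q_i}$$
are isotopy equivalences on interiors. They therefore induce equivalences of cubes of diffeomorphism groups. Isotopy extension gives fibre sequences, natural in $S$,
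$$\mathrm{Diff}_\partial\Big(\overline{M\setminus\textstyle\bigcup_{i\notin S}Q_i}\Big)\to\mathrm{Diff}_\partial(M)\to\mathrm{Emb}\Big(\textstyle\bigcup_{i\notin S}Q_i,M\Big).$$
So the total homotopy fibre of the cube of diffeomorphism groups is the loop space of that of the cube in (Q4).

Passing to Torelli groups does not change this total fibre, since the quotients form a cube of discrete groups and injective maps. Hence the total fibre of $B_\bullet$ has $\pi_j=0$ for $1\le j<\nu(k)$. This proves Step 1.

Components of finite homotopy limits of nilpotent spaces are nilpotent. As $N$ is arbitrary, Step 1 together with (Q2) and (Q3) also shows that $B_\emptyset$ is nilpotent with finitely generated homotopy groups.

**Step 2. The bottom map is an isomorphism on $\pi_j$ for $2\le j\le N$.**

As a cube of graded vector spaces, $V_\bullet$ is a direct sum indexed by subsets $J\subset[k]$. The summand for $J$ is spanned by the generators whose legs, apart from those in $H_0$, involve exactly the $H_i$ with $i\in J$.

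If $J\ne[k]$, this summand is constant in some direction of the cube, so its total complex is acyclic. If $J=[k]$, its graphs have at least $k$ legs, so by Lemma 2.1 they have degree at least $(n-1)k-2n+3$.

Filter the total fibre of the cube of chain complexes $V_\bullet^\vee$ by graph degree. It follows that this total fibre has no homology below degree
$$(n-1)k-2n+3-k=\nu(k).$$
Now apply (Q5a).

**Step 3. The right map is an isomorphism on $\pi_j$ for $2\le j\le N$, after tensoring its source with $\mathbb R$.**

Let $S\ne\emptyset$. By Propositions 2.2 and 5.3 and by (Q1), the map $\mathcal M_S\to\Omega^*(B_S)$ is a cohomology isomorphism in degrees $\le N'$. By (Q2) and (Q5b), the map $\pi_j(B_S)\otimes\mathbb R\to\pi_j(Y_S)$ is an isomorphism for $2\le j\le N+k+1$.

The homotopy limit over a punctured $k$-cube is obtained by $k-1$ rounds of homotopy pullbacks. In each round apply the five lemma to the Mayer–Vietoris sequences, which on the $Y$ side are $\mathbb R$-linear by (Q5a). Each round loses at most one degree at the top of the range. This proves Step 3.

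Steps 1–3 show that the linearisation of $\mathcal M_\emptyset\to\Omega^*(B_\emptyset)$ is an isomorphism in degrees $2\le j\le N$.

**Step 4. The linearisation is an isomorphism in degree one.**

Put $p=p_{(n+1)/4}$. By the proof of Lemma 2.1, the generators of degree one are the following, whenever the indices are integers:

* the graphs $\kappa_p(v)$;
* the single edge with both ends decorated by $p$;
* the element $\xi_{(n+1)/2}$.

The last two have linear differentials $\kappa_{p^2}$ and $\kappa_{\mathcal L_{(n+1)/2}}$. These are linearly independent, since the second involves $\kappa_{p_{(n+1)/2}}$. So $H^1(V_\emptyset)$ consists of the cocycles $\kappa_p(v)$. Its dimension is $2g$ if $n\equiv3\pmod4$, and zero otherwise.

By (Q3), the group $\pi_1B_\emptyset$ is rationally abelian, $H^1(B_\emptyset;\mathbb R)$ has this same dimension, and $H^1(B;\mathbb R)\to H^1(B_\emptyset;\mathbb R)$ is onto. By (Q1), the classes $\kappa_p(v)$ span $H^1(B;\mathbb R)$. So $H^1(V_\emptyset)\to H^1(B_\emptyset;\mathbb R)$ is onto, and hence is an isomorphism.

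**Step 5. One map works for all $N$.**

Write $\mathcal G=\mathcal G_g\otimes\mathbb R$. The map $I$ on $\mathcal G$ was fixed at the start, and only the primitives $I(\xi_i)$ depend on $N$. We have shown that for every $N$ some choice of primitives makes the linearisation an isomorphism in degrees $\le N$. Call such a choice *$N$-good*.

By Step 4, $I$ is injective on $H^1(\mathcal G)$. So it has a minimal relative Sullivan model
$$\mathcal G\to\mathcal G\otimes\Lambda Z\xrightarrow{\ \simeq\ }\Omega^*(B_\emptyset).$$
Up to an exact form, any primitive of $I(\kappa_{\mathcal L_i})$ is the image of an element $\zeta_i$ with $d\zeta_i=\kappa_{\mathcal L_i}$. Let $\bar\zeta_i\in Z$ be the component of $\zeta_i$ in $Z$.

Apply the five lemma to the linear parts of the map $\mathcal G\otimes\Lambda(\xi_i)\to\mathcal G\otimes\Lambda Z$ sending $\xi_i$ to $\zeta_i$. It shows that, for an $N$-good choice, the $\bar\zeta_i$ form a basis of $Z$ in degrees $<N$. Hence $Z$ is one-dimensional in each positive degree $4i-2n-1$, and zero otherwise.

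For each $i$ separately, take $\zeta_i$ from an $N$-good choice with $N>4i$. The resulting $\bar\zeta_i$ form a basis of $Z$. By the five lemma and (Q5b), the corresponding map $\mathcal M_g\otimes\mathbb R\to\Omega^*(B_\emptyset)$ is a quasi-isomorphism. ∎

## 7. Proof of Theorem B

Take $g=0$, so that there are no legs and $e=0$. By Theorem A, the real homotopy groups of $B\mathrm{Diff}_\partial(D^{2n})$ are dual to the cohomology of the complex spanned by connected graphs and the $\xi_i$.

The differential on graphs is now edge contraction, which preserves the product of all decorations. The summand with trivial product is $GC_{2n}$.

Consider the summand where the product has $t\ge1$ factors $p_i$. It is the complex of coinvariants, under a finite group, of the complex in which these factors are distinguishable markings $1,\dots,t$. There, unmarked vertices have valence at least 3 and marked vertices are unrestricted, except that the isolated vertex $\kappa_{p_i}$ is present only if $4i>2n$.

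Say that a graph *has an antenna* if marking 1 sits alone on a univalent vertex. The edge at that vertex is the antenna. Filter by the number of edges other than the antenna. The associated graded differential contracts the antenna if there is one, and is zero otherwise.

Contracting an antenna gives a graph without an antenna, since there are no unmarked bivalent vertices. Conversely, in a graph without an antenna we can move marking 1 onto a new antenna. The result is admissible unless the graph was a single vertex carrying only marking 1. These two operations are mutually inverse, and they identify automorphism groups together with their signs on edges.

So the summand is acyclic for $t\ge2$. For $t=1$ its cohomology is spanned by $\kappa_{p_i}$, when that graph is present. The cohomology of connected graphs is therefore
$$H^*(GC_{2n})\oplus\langle\kappa_{p_i}:n/2<i<n\rangle .$$

For $n/2<i<n$, the class of $d\xi_i$ is a nonzero multiple of $\kappa_{p_i}$. For $i\ge n$ it is zero, because every monomial of $\mathcal L_i$ in $P$ has at least two factors. What remains is $H^*(GC_{2n})$, together with one class in each degree $4i-2n-1$ for $i\ge n$. This is the first formula.

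For the second, smoothing theory [KS] gives Morlet's equivalence
$$B\mathrm{Diff}_\partial(D^{2n})\simeq\Omega_0^{2n}(\mathrm{Top}(2n)/O(2n)),$$
and shows that $\pi_j(\mathrm{Top}(2n)/O(2n))$ is finite for $j\le2n$. The map $BO(2n)\to B\mathrm{Top}(2n)$ is injective on rational homotopy groups, because the Euler class and the rational Pontryagin classes are defined for oriented topological bundles. The long exact sequence of homotopy groups now gives the formula. ∎

## 8. Proof of Theorem C

**(1)** The ring $\mathcal A_g$ is the direct summand $s=0$ of $H^*(\mathcal M_g)$. By Theorem A and Proposition 5.3, it injects into $H^*(B\mathrm{Tor}_g;\mathbb Q)$.

For $4i\le n$, the class $p_i(T_\pi)$ vanishes on the total space over $B\mathrm{Tor}_g$, since it vanishes on the section and on the $(n-1)$-connected fibre. So every $\kappa_c$ restricts to the element of $\mathcal A_g$ obtained by setting these $p_i$ to zero.

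The group $\mathrm{Diff}(W_g,D^{2n})/\mathrm{Tor}_g$ is arithmetic [Kr], so it has finite rational cohomological dimension. By the multiplicativity of the Serre filtration, the kernel of restriction to $B\mathrm{Tor}_g$ is a nilpotent ideal. This proves (1).

**(2)** Since $\mathcal A_g$ is a countable commutative $\mathbb Q$-algebra, an element is nilpotent exactly when every homomorphism to $\mathbb C$ kills it. We show that such homomorphisms and Frobenius data give the same values of the $\kappa_c$.

*From a datum to a homomorphism.* Let $\varepsilon:A\to A/\mathfrak m=\mathbb C$ be the quotient map, and define $t\in A$ by $\int ta=\varepsilon(a)$. Then $t\mathfrak m=0$, and
$$\int t^2=\sum_j\varepsilon(b_j)\varepsilon(b_j^\vee)=\varepsilon(e)=0 .$$
Also $\int t=1$ and $\int1=\int\mathcal L_0=0$. So $1$ and $t$ span a hyperbolic plane. Identify its orthogonal complement isometrically with $H\otimes\mathbb C$. Then
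$$\mathfrak m=(H\otimes\mathbb C)\oplus\mathbb Ct,\qquad e=\sum_j u_ju_j^\#+2t,$$
and for $f,f'\in\mathfrak m$,
$$\int ff'=\sum_j\int fu_j\cdot\int u_j^\#f' .\tag{4}$$
As $t\mathfrak m=0$, the term $2t$ in $e$ does not affect any monomial of degree $>2n$. So $\kappa_c(v_1,\dots,v_r)\mapsto\int cv_1\cdots v_r$ respects the relations (2), and sends $\kappa_c$ to $\int c(p,e)$.

*From a homomorphism to a datum.* Let $Q=P\otimes\mathrm{Sym}(H)\otimes\mathbb C$, with augmentation ideal $J$. Define $\int:Q\to\mathbb C$ by the given homomorphism on monomials of degree $>2n$, by the intersection form on $\mathrm{Sym}^2H$, and by zero on the remaining monomials. Then (4) holds for all $f,f'\in J$. It is immediate if $f$ or $f'$ lies in $H$, and for other monomials it is (2).

Choose $v,w\in H$ with $\int vw=1$, and put $t=vw-\sum_j(\int vwu_j)u_j^\#$. Then $\int t=1$ and $t\perp H$, so $t\perp J$ by (4). In particular, $J$ contains the radical of the pairing on $Q$. By (4) again, for every $f\in J$ the element
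$$f-\sum_j\Big(\int fu_j\Big)u_j^\#-\Big(\int f\Big)t$$
lies in that radical. So the quotient $A$ of $Q$ by the radical is $\mathbb C1\oplus(H\otimes\mathbb C)\oplus\mathbb Ct$. With $\mathfrak m$ the image of $J$, this is a Frobenius datum inducing the given homomorphism.

**(3)** We may assume $g\ge1$. Choose $e_j\in\mathbb C^\times$ and $p_{ij}\in\mathbb C$ for $1\le j\le g$ and $n/4<i<n$. Take
$$A=\mathbb C[t]/(t^2)\times\prod_{j=1}^g(\mathbb C\times\mathbb C).$$
On the first factor put $\int(a+bt)=b$ and $p_i=0$. On the $j$th pair put $\int(y,y')=(y-y')/e_j$ and $p_i=(p_{ij},p_{ij})$. Let $\mathfrak m$ be the maximal ideal corresponding to the first factor.

The element $e$ is $2t$ on the first factor and $(e_j,-e_j)$ on the $j$th pair. So every polynomial in the Pontryagin classes has integral zero, and we have a Frobenius datum.

Put $p_{nj}=e_j^2$. For every nonconstant monomial $c$ in the $p_i$ with $n/4<i\le n$, this datum gives
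$$\kappa_{ec}\longmapsto2\sum_{j=1}^gc(p_{\bullet j}).$$
The other $\kappa$-classes of positive degree map to zero. These power sums generate the $\Sigma_g$-invariants of the polynomial ring on the $g\lceil3n/4\rceil$ variables $p_{ij}$. By (2), the ring $R^*(W_g,D^{2n})$ surjects onto this invariant ring, which has Krull dimension $g\lceil3n/4\rceil$. Finally, $R^*(W_g)$ surjects onto $R^*(W_g,D^{2n})$. ∎
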